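\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[text={144mm,220mm},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OQ}{\overline{\Q}}
\newcommand{\OZ}{\overline{\Z}}
\newcommand{\gal}{\mathfrak{g}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Almost Linear Bounds on Torsion of $\Q$-Curves}
\author{Claude}
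\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\Q$-curve over a number field of degree $d$ has $O_\epsilon(d^{1+\epsilon})$ rational torsion points. The exponent is best possible, and the bound is unconditional and effective. The same holds for elliptic curves whose geometric isogeny class has a bounded number of Galois conjugates. In particular, the bound conjectured by Clark and Pollack for $j$-invariants of any fixed degree holds with exponent $1+\epsilon$, extending a theorem of Bourdon on rational $j$-invariants. We deduce a uniform bound, again with optimal exponent, for abelian varieties that decompose geometrically into elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation and conventions}
Number fields are subfields of $\OQ$, and $\gal_F\coloneqq\Gal(\OQ/F)$. We write $\chi_p$ for the $p$-adic cyclotomic character, $\OZ_p$ for the valuation ring of $\OQ_p$, and $\tau(N)$ for the number of positive divisors of $N$. The Tate modules of an elliptic curve $E$ are $T_pE$ and $TE=\prod_pT_pE$. Isogenies are taken over $\OQ$ unless a field is named, and ``CM'' means complex multiplication over $\OQ$.

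\subsection{Linear growth: the CM case}
By Merel's theorem \cite{Merel}, the size of the torsion subgroup of an elliptic curve over a number field $F$ is bounded in terms of $d=[F:\Q]$. The explicit bounds of Oesterl\'e and Parent \cite{Parent} are at least exponential in $d$. The truth is expected to be close to linear (see \cite{HS}), as it is for CM curves.

\begin{thm}[Clark--Pollack \cite{CP15}]\label{CMTHM}
There is an effective absolute constant $C$ such that $\#E(F)[\tors]\le Cd\log\log d$ for every CM elliptic curve $E$ over a number field $F$ of degree $d\ge3$.
\end{thm}

Breuer \cite{Breuer} showed that every CM curve attains this order of magnitude along a suitable sequence of fields.

Without CM, several families have been treated. For curves with $j(E)\in\Q$, Clark and Pollack obtained the bound $O_\epsilon(d^{5/2+\epsilon})$, and they conjectured a polynomial bound whenever $[\Q(j(E)):\Q]$ is fixed \cite[Thm.~1.3, Conj.~1.4]{CP18}. Genao \cite{Genao} gave polynomial bounds within a single isogeny class. Bourdon and Genao \cite{BG} gave a polynomial bound that is uniform over all isogeny classes containing a rational $j$-invariant. Most recently, Bourdon \cite{Bourdon} reached $O_\epsilon(d^{1+\epsilon})$ for non-CM curves with $j(E)\in\Q$. The uniform results on this list draw on classifications of Galois images that are special to $\Q$.

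\subsection{Isogeny classes with few conjugates: definition and examples}
The group $\gal_\Q$ permutes the isogeny classes of elliptic curves over $\OQ$. Let $\nu(E)$ be the size of the orbit of the class of $E$. A \textbf{$\Q$-curve} is an elliptic curve with $\nu(E)=1$, that is, one isogenous to all its conjugates.

\begin{example}\label{EX}\mbox{ }
\begin{itemize}
\item[a)] If $E$ is isogenous to $E'$, then $\nu(E)\le[\Q(j(E')):\Q]$.
\item[b)] Every CM elliptic curve is a $\Q$-curve, because its isogeny class is determined by its CM field.
\item[c)] Let $A$ be a $g$-dimensional abelian variety over a number field $F_0$. Then $\gal_{F_0}$ permutes the isogeny classes of elliptic factors of $A_{/\OQ}$, so each such factor $E$ has $\nu(E)\le g[F_0:\Q]$.
\end{itemize}
\end{example}

\begin{remark}
Elkies \cite{Elkies} showed that a non-CM $\Q$-curve is isogenous to a curve over a multiquadratic field. No bound on the degree of that field is known. So there is no known reduction of the study of $\Q$-curves to that of $j$-invariants of bounded degree, even up to isogeny.
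\end{remark}

\subsection{Almost linear growth: main results}

\begin{thm}\label{MAINTHM}
For all $n\in\Z^+$ and $\epsilon>0$ there is an effective constant $C(n,\epsilon)$ such that
\[ \#E(F)[\tors]\le C(n,\epsilon)\,[F:\Q]^{1+\epsilon} \]
for every number field $F$ and every elliptic curve $E_{/F}$ with $\nu(E)\le n$.
\end{thm}

By Example \ref{EX}b) and Breuer's theorem, the exponent cannot be lowered for any $n$, and $\epsilon$ cannot be taken to be $0$. Example \ref{EX}a) gives the following case, which is the conjecture of Clark and Pollack with the optimal exponent.

\begin{cor}\label{JCOR}
If $E_{/F}$ is an elliptic curve with $[\Q(j(E)):\Q]\le d_0$, then
\[ \#E(F)[\tors]\le C(d_0,\epsilon)\,[F:\Q]^{1+\epsilon}. \]
\end{cor}

For non-CM curves we prove something more precise.

\begin{thm}\label{TAUTHM}
For all $n\in\Z^+$ there is an effective constant $b(n)$ with the following property. Let $E_{/F}$ be a non-CM elliptic curve over a number field, with $\nu(E)\le n$. If $E(F)$ has a subgroup of order $N$, then
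\[ N\le 2\,\tau(N)^{b(n)}\,[F:\Q]. \]
\end{thm}

We also obtain a result in higher dimension. Its exponent is optimal, as the $g$th power of a CM elliptic curve over $\Q$ shows.

\begin{thm}\label{AVTHM}
Let $g,n\in\Z^+$ and $\epsilon>0$. Let $A$ be a $g$-dimensional abelian variety over a number field $F$. Suppose that $A$ is isogenous over $\OQ$ both to a product of elliptic curves and to an abelian variety defined over a field of degree at most $n$. Then
\[ \#A(F)[\tors]\ll_{g,n,\epsilon}[F:\Q]^{g+\epsilon}. \]
\end{thm}

\begin{remark}
For non-CM curves with $j$-invariant of fixed degree, Hypothesis 4 of \cite{Bourdon} predicts that the torsion subgroup has order $O(d)$ and exponent $O(d^{1/2})$. Corollary \ref{JCOR} proves the first prediction up to a factor $d^\epsilon$. We do not remove that factor or prove the second prediction, and our constants depend on $n$.
\end{remark}

\subsection{The plan of the paper}
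In \S2 we adapt the argument of Kamienny \cite{Kamienny}, Merel and Parent to certain points of $X_0(p^t)$ of unbounded degree. Only the number of conjugates nearest to the cusp needs to be bounded.

In \S3 we prove our main group-theoretic tool. It bounds the orbit of a tuple of torsion points from below, in terms of the relative position of two one-dimensional tori. The bound does not depend on the Tate lattice, so it is uniform across an isogeny class. It takes the place of a classification of Galois images.

In \S4 we recall the Galois representation attached to an isogeny class, following Ribet \cite{Ribet} and Elkies \cite{Elkies}, and reduce to one prime at a time.

In \S5 we prove the main results. A supersingular place above $p$ gives the required bound at once. If there is none, the inertia groups above $p$ supply the tori. Were these all close to one another, we would obtain an everywhere unramified isogeny character. We exclude this by the method of Momose \cite{Momose}, which Banwait and Derickx \cite{BD} made uniform over fields of given degree, together with the result of \S2.

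\section{Points of $X_0(p^t)$ near the cusp}

Given a prime $p$, we put $\ell=3$ if $p\ne3$ and $\ell=5$ if $p=3$. Let $v$ be the valuation on $\OQ_\ell$ with $v(\ell)=1$. The curve $X_0(p^t)$ has good reduction at $\ell$. The noncuspidal points in the residue disc of $\infty$ are the pairs
\[ x_q=(\OQ_\ell^\times/q^{\Z},\ \mu_{p^t}),\qquad 0<v(q)<\infty. \]

\subsection{The winding quotient}
Let $\TT$ be the Hecke algebra of $J_0(p^t)$, let $\mathbf e$ be the winding element, let $\mathcal I\subset\TT$ be its annihilator, and put $J_{\mathbf e}=J_0(p^t)/\mathcal IJ_0(p^t)$.

\begin{thm}[{Parent \cite[\S1.2]{Parent}}]\label{PARENTTHM}
The group $J_{\mathbf e}(\Q)$ is finite. If $R\in\Z^+$ and $p^t\ge129(3R)^6$, then $T_1\mathbf e,\dots,T_R\mathbf e$ are linearly independent in $\TT\mathbf e/\ell\TT\mathbf e$.
\end{thm}

The pairing $(T,f)\mapsto a_1(Tf)$ identifies the integral cusp forms killed by $\mathcal I$ with the dual of $\TT/\mathcal I\cong\TT\mathbf e$. So if $p^t\ge129(3R)^6$, there are cusp forms
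\begin{equation}\label{FORMS}
f_j=q^j+\sum_{i>R}a_i(f_j)q^i\in\Z_\ell[[q]]\qquad(1\le j\le R)
\end{equation}
such that $f_j\,dq/q$ is the pullback of an invariant differential on $(J_{\mathbf e})_{/\Q_\ell}$.

\subsection{Few conjugates nearest the cusp}

\begin{prop}\label{CUSPPROP}
For all $n\in\Z^+$ there is an effective $B_0(n)$ with the following property. Let $L$ be a number field and let $x\in X_0(p^t)(L)$. Suppose that:
\begin{itemize}
\item[(i)] for each embedding $\iota\colon L\to\OQ_\ell$ we have $\iota(x)=x_{q_\iota}$ for some $q_\iota$;
\item[(ii)] the minimum $v_0$ of the $v(q_\iota)$ is at least $\frac1{2n}$ and is attained by at most $n$ embeddings.
\end{itemize}
Then $p^t<B_0(n)$.
\end{prop}

\begin{proof}
Choose an integer $R\ge n$ such that
\[ \frac{i-n}{2n}-\log_3i>\log_3n\qquad\text{for all }i>R. \]
Put $B_0(n)=129(3R)^6$, and suppose that $p^t\ge B_0(n)$.

\medskip\noindent
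Step 1: Let $\phi\colon X_0(p^t)\to J_{\mathbf e}$ be the natural map with $\phi(\infty)=0$. The differential giving $f_j$ defines a logarithm, which is a homomorphism $J_{\mathbf e}(\OQ_\ell)\to\OQ_\ell$. Its value at $\phi(x_q)$ is obtained by integrating $f_j\,dq/q$ termwise. The point $\sum_\iota\phi(\iota(x))$ is $\Q$-rational, hence torsion, so its logarithm is zero. Putting $S_i=\sum_\iota q_\iota^i$, we get from \eqref{FORMS} that
\[ \frac{S_j}j=-\sum_{i>R}a_i(f_j)\frac{S_i}i. \]
Now $v(S_i)\ge iv_0$ and $v(i)\le\log_3i$. Hence
\begin{equation}\label{POWERSUMS}
v(S_j)-jv_0>\log_3n\qquad(1\le j\le n).
\end{equation}

\noindent
Step 2: Choose $q_0$ of valuation $v_0$. The numbers $q_\iota/q_0$ are integral, and exactly $h$ of them are units, for some $1\le h\le n$. Let $\Sigma_i$ be their $i$th elementary symmetric function. Exactly one monomial of $\Sigma_h$ is a unit, so $\Sigma_h$ is a unit. Newton's identity
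\[ h\Sigma_h=\sum_{j=1}^h(-1)^{j-1}\Sigma_{h-j}\,S_j/q_0^j \]
and \eqref{POWERSUMS} now give $v(h)>\log_3n$. This is impossible, since $h\le n$.
\end{proof}

\section{A criterion for large orbits}

Let $W$ be a two-dimensional $\Q_p$-vector space. By a \textbf{projector} we mean an idempotent of rank one in $\End W$. For projectors $\pi,\pi'$ and an open subgroup $U\subset\Z_p^\times$, put
\[ \kappa(\pi,\pi')\coloneqq1-\tr(\pi\pi'),\qquad D(\pi,U)\coloneqq\{1+(u-1)\pi\mid u\in U\}. \]
Then $D(\pi,U)$ is a subgroup of $\GL(W)$ isomorphic to $U$. For lattices $\Lambda\subset\Lambda'$ in $W$, let $H(\Lambda,\Lambda')$ be the group of $\gamma\in\GL(W)$ that preserve $\Lambda$ and fix each point of $\Lambda'/\Lambda\subset W/\Lambda$.

\subsection{Projectors far apart}
As in Katz \cite{Katz}, we detect torsion in an isogeny class by means of $\det(\gamma-1)$. We will exploit the fact that the determinant is a quadratic form.

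\begin{thm}\label{TORITHM}
Let $G\subset\GL(W)$ be a compact subgroup containing $D(\pi,U)$ and $D(\pi',U')$, where $U$ and $U'$ have index at most $m$ in $\Z_p^\times$. Let $H=H(\Lambda,\Lambda')$, where $[\Lambda':\Lambda]=p^a$. Then
\[ [G:G\cap H]\ge\frac{|\kappa(\pi,\pi')|_p}{4m^2}\,p^a. \]
\end{thm}

\begin{proof}
Put $\kappa=\kappa(\pi,\pi')$. We may assume $\kappa\ne0$.

\medskip\noindent
Step 1: We have $\det(X+Y)-\det X-\det Y=\tr X\tr Y-\tr XY$ on $\End W$. This bilinear form takes the value $\kappa$ at $(\pi,\pi')$ and vanishes at $(\pi,\pi\pi')$ and $(\pi',\pi\pi')$. Since $\pi$, $\pi'$ and $\pi\pi'$ are singular,
\begin{equation}\label{DET}
\det(x\pi+y\pi'+z\pi\pi')=\kappa xy\qquad(x,y,z\in\Q_p).
\end{equation}

\noindent
Step 2: Give $\Z_p^2$ its Haar probability measure. Let $J\subset\End W$ be a $\Z_p$-submodule with $\det J\subset p^a\Z_p$, and consider the $\Z_p$-module
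\[ M_J=\{(x,y)\in\Z_p^2\mid x\pi+y\pi'+z\pi\pi'\in J\text{ for some }z\in\Q_p\}. \]
We claim that $M_J$ has measure at most $p^{-a}/|\kappa|_p$. This is clear if its rank is less than $2$. Otherwise let $(x_1,y_1),(x_2,y_2)$ be a basis. Applying \eqref{DET} to these vectors and their sum shows that $x_1y_1$, $x_2y_2$ and $x_1y_2+x_2y_1$ lie in $\kappa^{-1}p^a\Z_p$. So does $x_1y_2-x_2y_1$, because
\[ (x_1y_2-x_2y_1)^2=(x_1y_2+x_2y_1)^2-4(x_1y_1)(x_2y_2). \]
The measure of $M_J$ is $|x_1y_2-x_2y_1|_p$, which proves the claim.

\medskip\noindent
Step 3: The set $\Omega=\{(x,y)\mid 1+x\in U,\ 1+y\in U'\}$ has measure at least $1/(4m^2)$. Write $\alpha_x=1+x\pi$ and $\beta_y=1+y\pi'$, and partition $\Omega$ according to the coset $\alpha_x\beta_yH$. There are at most $[G:G\cap H]$ parts.

Fix a part and a point $(x_0,y_0)$ in it. Define a measure-preserving map $(x,y)\mapsto(x',y')$ by
\[ 1+x'=\frac{1+x}{1+x_0},\qquad 1+y'=\frac{1+y}{1+y_0}. \]
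For $(x,y)$ in the chosen part we have $\beta_{y_0}^{-1}\alpha_{x_0}^{-1}\alpha_x\beta_y\in H$, so $\alpha_{x'}\beta_{y'}\in\beta_{y_0}H\beta_{y_0}^{-1}$. Therefore
\[ x'\pi+y'\pi'+x'y'\pi\pi'=\alpha_{x'}\beta_{y'}-1 \]
lies in $J\coloneqq\{X\in\End W\mid X\beta_{y_0}\Lambda'\subset\beta_{y_0}\Lambda\}$. That is, $(x',y')\in M_J$. Since $\det J\subset p^a\Z_p$, Step 2 shows that each part has measure at most $p^{-a}/|\kappa|_p$. Summing over the parts gives the theorem.
\end{proof}

\subsection{Projectors close together}
When $\kappa$ is always small, the group is nearly reducible. The next lemma is a variant of the usual computation with ideals of reducibility (cf.\ \cite[\S1.5]{BC}).

\begin{lemma}\label{REDLEMMA}
Let $\mathcal G\subset\GL_2(\OQ_p)$ be a subgroup whose elements have eigenvalues in $\OZ_p^\times$. Let $\pi=\operatorname{diag}(1,0)$ and $s\in\Z^+$, and suppose that $1-\tr(\pi\gamma\pi\gamma^{-1})\in p^s\OZ_p$ for all $\gamma\in\mathcal G$. Then for all $\gamma,\gamma'\in\mathcal G$:
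\begin{itemize}
\item[a)] $\gamma_{11}$ and $\gamma_{22}$ are units, and $\gamma_{12}\gamma'_{21}\in p^s\OZ_p$;
\item[b)] $(\gamma\gamma')_{22}\equiv\gamma_{22}\gamma'_{22}\pmod{p^s}$;
\item[c)] $\gamma_{22}$ is congruent modulo $p^{s/2}$ to an eigenvalue of $\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $1-\tr(\pi\gamma\pi\gamma^{-1})=-\gamma_{12}\gamma_{21}/\det\gamma$, so $\gamma_{12}\gamma_{21}\in p^s\OZ_p$. Thus $\gamma_{11}\gamma_{22}$ is a unit. As $\gamma_{11}+\gamma_{22}$ is integral, both diagonal entries are units. Put
\[ X=\gamma_{11}\gamma'_{11}\gamma'_{12}\gamma_{21},\qquad Y=\gamma_{22}\gamma'_{22}\gamma_{12}\gamma'_{21}. \]
Then $XY\in p^{2s}\OZ_p$. Also $X+Y\in p^s\OZ_p$, since
\[ (\gamma\gamma')_{12}(\gamma\gamma')_{21}=X+Y+\gamma_{11}\gamma_{22}\gamma'_{12}\gamma'_{21}+\gamma'_{11}\gamma'_{22}\gamma_{12}\gamma_{21}. \]
So $X/p^s$ and $Y/p^s$ are integral. This proves a), and b) follows. For c), note that the characteristic polynomial of $\gamma$ takes the value $-\gamma_{12}\gamma_{21}$ at $\gamma_{22}$.
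\end{proof}

\section{The Galois representation of an isogeny class}

From here through \S5.1, $E_{/F}$ is a non-CM elliptic curve with $\nu(E)\le n$. Put $V=TE\otimes\Q$ and $V_p=T_pE\otimes\Q$. Let $k\subset F$ be the fixed field of the stabilizer of the isogeny class of $E$, so that $[k:\Q]\le n$.

\subsection{Descent up to isogeny}
For $\sigma\in\gal_k$, the $\Q$-vector space $\Hom({}^\sigma\!E,E)\otimes\Q$ has dimension one. Choose a nonzero element $\lambda_\sigma$ and put
\[ \rho(\sigma)\coloneqq\lambda_\sigma\circ\sigma\in\GL(V). \]
Since $\lambda_\sigma\circ{}^\sigma\!\lambda_{\sigma'}$ is a rational multiple of $\lambda_{\sigma\sigma'}$, the map $\rho$ is a homomorphism modulo $\Q^\times$. For the same reason,
\[ \delta\colon\gal_k\to\Q^\times/\Q^{\times2},\qquad\sigma\mapsto\deg\lambda_\sigma \]
is a homomorphism. It is trivial on $\gal_F$ and is unchanged if $E$ is replaced by an isogenous curve. Let $L$ be the fixed field of its kernel. Then $L\subset F$, and $L/k$ is Galois with group killed by $2$. For $\sigma\in\gal_L$ we normalize $\deg\lambda_\sigma=1$, which determines $\rho(\sigma)$ up to sign.

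The Weil pairing gives $\det\rho_p(\sigma)=\deg(\lambda_\sigma)\chi_p(\sigma)$. So
\[ \widetilde\rho_p(\sigma)\coloneqq\pm(\deg\lambda_\sigma)^{-1/2}\rho_p(\sigma) \]
defines a homomorphism $\gal_k\to\GL(V_p\otimes\OQ_p)/\{\pm1\}$ of determinant $\chi_p$.

\begin{lemma}\label{DESCENT}
There are an elliptic curve $(E_0)_{/L}$ and an isogeny $E\to E_0$ such that the resulting representation $r\colon\gal_L\to\GL(V)$ attached to $E_0$ satisfies $r(\sigma)=\pm\rho(\sigma)$ for all $\sigma\in\gal_L$.
\end{lemma}

\begin{proof}
For $\sigma\in\gal_L$, the lattice $\rho(\sigma)TE$ depends only on the coset $\sigma\gal_F$. The sum of these finitely many lattices is stable under $\rho(\gal_L)$, and it is the Tate module of the target of an isogeny $\varphi\colon E\to E_0$. The quasi-isogeny $\varphi\lambda_\sigma({}^\sigma\!\varphi)^{-1}\colon{}^\sigma\!E_0\to E_0$ is bijective on Tate modules, so it is an isomorphism. Hence $j(E_0)\in L$, and we may take $E_0$ to be defined over $L$. These isomorphisms then lie in $\operatorname{Aut}E_0=\{\pm1\}$.
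\end{proof}

Put $K=L(E_0[12])$. We have no bound on $[K:\Q]$, but the following properties suffice. Set
\[ c=2\,\#\GL_2(\Z/12\Z),\qquad e=2^{n+2}nc. \]

\begin{lemma}\label{KLEMMA}\mbox{ }
\begin{itemize}
\item[a)] For all $\sigma\in\gal_k$ we have $\sigma^c\in\gal_K$.
\item[b)] Every local degree of $K/\Q$ is at most $e$. At odd primes, the ramification indices of $L/\Q$ are at most $2n$.
\item[c)] At each finite place of $K$, the curve $E_0$ has good or split multiplicative reduction.
\end{itemize}
\end{lemma}

\begin{proof}
a) We have $\sigma^2\in\gal_L$, and $\Gal(K/L)$ embeds in $\GL_2(\Z/12\Z)$.

b) A completion of $k$ has at most $2^{n+2}$ square classes, and this bounds the local degrees of $L/k$. At an odd prime, the inertia group in $\Gal(L/k)$ is tame, hence cyclic, hence of order at most $2$.

c) Since $E_0[3]$ and $E_0[4]$ are $K$-rational, the reduction is semistable by Raynaud's criterion \cite[Exp.~IX, Prop.~4.7]{SGA7}. At a nonsplit multiplicative place, the decomposition group would act nontrivially on a quotient of $E_0[3]$.
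\end{proof}

For a finite place $w$ of $\OQ$, let $I_w\subset\gal_K$ be its inertia group. By part c), $I_w$ acts unipotently on $V_p$ when $w\nmid p$.

\subsection{One prime at a time}
Fix a subgroup of $E(F)$ of order $N$. It has the form $\Lambda'/\Lambda$, where $\Lambda=TE$ and $\Lambda'\subset V$ is a lattice. For each prime $p\mid N$, put $H_p=H(\Lambda_p,\Lambda'_p)$ and
\begin{gather*}
\Gamma_p\coloneqq\{\sigma\in\gal_K\mid r_{p'}(\sigma)=1\text{ for all primes }p'>p\},\\
i_p\coloneqq[r_p(\Gamma_p):r_p(\Gamma_p)\cap H_p].
\end{gather*}

\begin{lemma}\label{PRODUCT}
We have $\prod_{p\mid N}i_p\le2[F:\Q]$.
\end{lemma}

\begin{proof}
List the primes dividing $N$ as $p_1>\dots>p_h$. Put $G_0=\gal_K$ and $G_j=G_{j-1}\cap r_{p_j}^{-1}(H_{p_j})$. Since $\Gamma_{p_j}\subset G_{j-1}$, we have $[G_{j-1}:G_j]\ge i_{p_j}$.

On $\gal_F$, the representation $r$ differs from that of $E$ by a character with values in $\{\pm1\}$. So the two agree over an extension $F'/F$ of degree at most $2$. Then $\gal_{F'K}\subset G_h$, and $[G_0:G_h]\le[F'K:K]\le2[F:\Q]$.
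\end{proof}

\section{The proofs of Theorems \ref{MAINTHM}, \ref{TAUTHM} and \ref{AVTHM}}

\subsection{The bound at a single prime}
All three theorems will follow from Lemma \ref{PRODUCT} and the next result.

\begin{thm}\label{LOCALTHM}
There is an effective $C_0(n)\ge1$ such that for each prime $p\mid N$, with $a=\ord_pN$, we have
\[ p^a\le C_0(n)\,(a+1)\,i_p. \]
\end{thm}

The proof splits according to the reduction of $E_0$ above $p$.

\subsubsection{Case 1}
Suppose that $(E_0)_{/K}$ has good supersingular reduction at some place $w\mid p$. Then $I_w\subset\Gamma_p$, so $I_w\cap r_p^{-1}(H_p)$ has index at most $i_p$ in $I_w$. Let $K'$ be the completion of its fixed field in $\overline{K_w}$. This is a discretely valued field with absolute ramification index $e'\le e\,i_p$.

The lattice $\Lambda_p$ defines an elliptic curve $E'$ over $K'$ that is $K'$-isogenous to $E_0$, and $\Lambda'_p/\Lambda_p$ is a subgroup of $E'(K')$ of order $p^a$. As $E'$ has good supersingular reduction, this subgroup lies in the formal group. Thus the integral power series $[p^a](X)/X$ has $p^a-1$ distinct roots in the maximal ideal of $K'$. The product of these roots divides the constant term $p^a$, so $p^a-1\le ae'$. We conclude that
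\[ p^a\le e\,(a+1)\,i_p. \]

\subsubsection{Case 2}
Suppose that the reduction is ordinary or multiplicative at every $w\mid p$. For each such $w$, the group $I_w$ acts by $\chi_p$ on a line in $V_p$ and trivially on the quotient. In particular, the profinite order of $r_p(I_w)$ has no prime factor larger than $p$. On the other hand, $I_w$ acts on $V_{p'}$ through a pro-$p'$ group for $p'\ne p$. So all prime factors of the order of $I_w/(I_w\cap\Gamma_p)$ are larger than $p$. Hence
\begin{equation}\label{INERTIA}
r_p(I_w)=r_p(I_w\cap\Gamma_p).
\end{equation}

The group $\chi_p(I_w)$ has index at most $e$ in $\Z_p^\times$, and it has a procyclic subgroup of index at most $2$. Call $\gamma\in r_p(I_w)$ \emph{large} if $\det\gamma$ topologically generates such a subgroup. Multiplying by an element of $r_p(I_w)$ of determinant $1$ preserves largeness. So the large elements topologically generate a subgroup of index at most $2$ in $r_p(I_w)$. A large element $\gamma$ has distinct eigenvalues $\det\gamma$ and $1$, so
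\[ \gamma=1+(\det\gamma-1)\pi_\gamma \]
for a projector $\pi_\gamma$. Let $\Pi$ be the set of all projectors $\rho_p(\sigma)\pi_\gamma\rho_p(\sigma)^{-1}$, where $\sigma\in\gal_k$ and $\gamma$ is large at some $w\mid p$.

\begin{lemma}\label{PILEMMA}
For each $\pi\in\Pi$, the group $r_p(\Gamma_p)$ contains $D(\pi,U)$ for some $U$ of index at most $2ce$ in $\Z_p^\times$.
\end{lemma}

\begin{proof}
Write $\pi=\rho_p(\sigma)\pi_\gamma\rho_p(\sigma)^{-1}$. By \eqref{INERTIA} we have $\gamma=r_p(\xi)$ for some $\xi\in\Gamma_p$. Put $\xi'=(\sigma\xi\sigma^{-1})^c$, which lies in $\gal_K$. Since $c$ is even, $r(\xi')=\rho(\sigma)r(\xi)^c\rho(\sigma)^{-1}$. Thus $\xi'\in\Gamma_p$ and
\[ r_p(\xi')=1+((\det\gamma)^c-1)\pi. \]
Take $U$ to be the closed subgroup generated by $(\det\gamma)^c$.
\end{proof}

\begin{prop}\label{APART}
There is an effective $B(n)\ge1$ such that $|\kappa(\pi,\pi')|_p\ge B(n)^{-1}$ for some $\pi,\pi'\in\Pi$.
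\end{prop}

\begin{proof}
Let $s\in\Z^+$, and suppose that
\begin{equation}\label{CLOSE}
\kappa(\pi,\pi')\in p^s\Z_p\qquad\text{for all }\pi,\pi'\in\Pi.
\end{equation}
We will show that $p^s\le B(n)$ for an effective $B(n)\ge1$. This suffices: for the least $s$ with $p^s>B(n)$, condition \eqref{CLOSE} then fails, so some pair has $|\kappa|_p\ge p^{1-s}\ge B(n)^{-1}$.

\medskip\noindent
Step 1: We construct an unramified character. Fix $\pi\in\Pi$ and a basis $\mathbf b_1,\mathbf b_2$ of $V_p$ in which $\pi=\operatorname{diag}(1,0)$. Let $\mathcal G\subset\GL_2(\OQ_p)$ be the preimage of $\widetilde\rho_p(\gal_k)$. The square of any element of $\mathcal G$ lies in the compact group $\pm r_p(\gal_L)$, so all eigenvalues are units. Conjugation by $\mathcal G$ preserves $\Pi$, so Lemma \ref{REDLEMMA} applies. By part b) of that lemma,
\[ \psi(\sigma)\coloneqq\bigl(\widetilde\rho_p(\sigma)_{22}\bigr)^{2c}\equiv\bigl(r_p(\sigma^c)_{22}\bigr)^2\pmod{p^{s/2}} \]
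defines a character $\psi\colon\gal_k\to(\OZ_p/p^{s/2}\OZ_p)^\times$ with open kernel.

Let $\sigma$ lie in the inertia group of $\gal_k$ at a finite place $w$, so that $\sigma^c\in I_w$. If $w\nmid p$, then $r_p(\sigma^c)$ is unipotent, and $\psi(\sigma)=1$ by Lemma \ref{REDLEMMA}c). If $w\mid p$, then every large $\gamma\in r_p(I_w)$ satisfies
\[ \gamma_{22}=1+(\det\gamma-1)\,\kappa(\pi,\pi_\gamma)\equiv1\pmod{p^s}. \]
These elements topologically generate a subgroup of index at most $2$, so again $\psi(\sigma)=1$. Thus $\psi$ is unramified at all finite places of $k$.

\medskip\noindent
Step 2: We evaluate $\psi$ above the prime $\ell\in\{3,5\}$ of \S2. Write $\ell\mathcal O_k=\prod\mathfrak l^{e_{\mathfrak l}}$. For each $\mathfrak l$, choose a place $w\mid\mathfrak l$ of $\OQ$ and an arithmetic Frobenius element $\sigma_{\mathfrak l}\in\gal_k$ at $w$. Since $\ell$ is totally positive, Artin reciprocity gives
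\[ \prod_{\mathfrak l}\psi(\sigma_{\mathfrak l})^{e_{\mathfrak l}}=1. \]
Put $Q_{\mathfrak l}=(\#\mathcal O_k/\mathfrak l)^c$. If $(E_0)_{/K}$ has good reduction at $w$, the eigenvalues of $r_p(\sigma_{\mathfrak l}^c)$ are algebraic integers of degree at most $2$, all of whose complex absolute values are $Q_{\mathfrak l}^{1/2}$. If the reduction is multiplicative, the eigenvalues are $1$ and $Q_{\mathfrak l}$. By Lemma \ref{REDLEMMA}c), some eigenvalue $\alpha_{\mathfrak l}$ is congruent to $r_p(\sigma_{\mathfrak l}^c)_{22}$ modulo $p^{s/2}$. Hence
\[ \beta\coloneqq\prod_{\mathfrak l}\alpha_{\mathfrak l}^{2e_{\mathfrak l}}\equiv1\pmod{p^{s/2}}. \]
The algebraic integer $\beta$ has degree at most $2^n$, and its conjugates have absolute value at most $5^{2cn}$. If $\beta\ne1$, taking the norm of $\beta-1$ gives
\[ p^{s/2}\le(1+5^{2cn})^{2^n}, \]
and we are done. So we may assume that $\beta=1$ for all the choices above. Comparing absolute values, every $\alpha_{\mathfrak l}$ is then $1$.

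Put $s'=\lceil s/2\rceil$. We have shown that at every $w\mid\ell$ the curve $(E_0)_{/K}$ has split multiplicative reduction, and that the decomposition group of $w$ in $\gal_K$ contains an element $\xi_w$ with
\begin{equation}\label{FROB}
r_p(\xi_w)_{22}\equiv1\pmod{p^{s'}},\qquad Q_w\coloneqq\chi_p(\xi_w)\in\Z,\qquad1<Q_w\le5^{cn}.
\end{equation}
We may round $s/2$ up to $s'$ here because the entries of $r_p(\xi_w)$ lie in $\Q_p$.

\medskip\noindent
Step 3: We construct a point on a modular curve. The entries of $r_p(\gal_L)$ are bounded elements of $\Q_p$. By Lemma \ref{REDLEMMA}a) we may therefore rescale $\mathbf b_1$ so that
\[ r_p(\gal_L)\subset\begin{pmatrix}\Z_p^\times&\Z_p\\p^s\Z_p&\Z_p^\times\end{pmatrix}. \]
This does not change the diagonal entries. The lattice $\Z_p\mathbf b_1+\Z_p\mathbf b_2$ is now the $p$-adic Tate module of an elliptic curve $(E_1)_{/L}$ that is $L$-isogenous to $E_0$.

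Let $w\mid\ell$. Tate uniformization of $E_1$ over $K_w$ gives an exact sequence
\[ 0\to\Z_p(1)\to T_pE_1\to\Z_p\to0, \]
with trivial action on the quotient. Let $y\in\Z_p$ be the image of $\mathbf b_1$. By \eqref{FROB} and $\det r_p=\chi_p$, we have $\xi_w\mathbf b_1\equiv Q_w\mathbf b_1\pmod{p^{s'}}$. Hence $(Q_w-1)y\equiv0\pmod{p^{s'}}$. Put
\[ t=s'-\max_{w\mid\ell}\ord_p(Q_w-1), \]
so that $p^{s/2}\le5^{cn}p^t$. It remains to bound $p^t$, and we may assume $t\ge1$. The vector $\mathbf b_1$ generates an $L$-rational cyclic subgroup $Z\subset E_1$ of order $p^t$. Since $p^t\mid y$, this subgroup is $\mu_{p^t}$ at every $w\mid\ell$. So the point $x=(E_1,Z)\in X_0(p^t)(L)$ satisfies condition (i) of Proposition \ref{CUSPPROP}.

\medskip\noindent
Step 4: We verify condition (ii). By Lemma \ref{KLEMMA}b), we have
\[ v(q_\iota)=-v(\iota(j(E_1)))\ge\frac1{2n}. \]
Let $\iota\ne\iota'$ be embeddings of $L$ that agree on $k$, so that $\iota'=\iota\sigma$ with $1\ne\sigma\in\Gal(L/k)$. Then $\iota'E_1$ and $\iota E_1$ are isogenous. By the definition of $L$, no isogeny between them has square degree. But an isogeny between Tate curves with parameters $q'$ and $q$ comes, up to sign, from a relation $(q')^i=q^j$ with $i,j\in\Z^+$, and its degree is $ij$. If $v(q')=v(q)$, then $i=j$ and the degree is a square. Therefore $v(q_\iota)\ne v(q_{\iota'})$.

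It follows that each valuation is attained by at most $[k:\Q]\le n$ embeddings. Proposition \ref{CUSPPROP} gives $p^t<B_0(n)$, which bounds $p^s$ effectively in terms of $n$.
\end{proof}

Apply Theorem \ref{TORITHM} to $G=r_p(\Gamma_p)$ and the projectors given by Proposition \ref{APART}. By Lemma \ref{PILEMMA} we may take $m=2ce$, and so
\[ p^a\le16c^2e^2B(n)\,i_p. \]
Together with Case 1, this proves Theorem \ref{LOCALTHM} with $C_0(n)=16c^2e^2B(n)$. \qed

\subsection{The proofs of Theorems \ref{MAINTHM} and \ref{TAUTHM}}
Put $b(n)=1+\log_2C_0(n)$. For $a\ge1$ we have $C_0(n)(a+1)\le(a+1)^{b(n)}$. Multiplying the bounds of Theorem \ref{LOCALTHM} over $p\mid N$ and using Lemma \ref{PRODUCT}, we get
\[ N\le\tau(N)^{b(n)}\prod_{p\mid N}i_p\le2\,\tau(N)^{b(n)}[F:\Q]. \]
This is Theorem \ref{TAUTHM}.

For every $\eta>0$ we have $\tau(N)\ll_\eta N^\eta$, with an effective constant. Taking $N=\#E(F)[\tors]$ therefore gives Theorem \ref{MAINTHM} for non-CM curves. For CM curves it follows from Theorem \ref{CMTHM}, applied over a cubic extension of $F$ if $[F:\Q]\le2$. \qed

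\subsection{The proof of Theorem \ref{AVTHM}}
By \cite{Silverberg}, every endomorphism of $A_{/\OQ}$ is defined over $F'=F(A[3])$, and $[F':F]\le\#\GL_{2g}(\Z/3\Z)$. Each abelian subvariety of $A_{/\OQ}$ is the image of an endomorphism, so it too is defined over $F'$. We thus obtain a filtration
\[ 0=A_0\subset A_1\subset\dots\subset A_g=A_{/F'} \]
whose successive quotients $E_i=A_i/A_{i-1}$ are elliptic curves over $F'$. By Example \ref{EX}c), $\nu(E_i)\le gn$ for each $i$. Theorem \ref{MAINTHM} now gives
\[ \#A(F)[\tors]\le\prod_{i=1}^g\#E_i(F')[\tors]\le C(gn,\epsilon/g)^g\,[F':\Q]^{g+\epsilon}, \]
and the theorem follows. \qed

\end{document}
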